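\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{claim}{Claim}
\renewcommand{\theclaim}{\Alph{claim}}
\newenvironment{subproof}{\par\noindent{\sl Proof of Claim~\theclaim.~}}{$\,\triangleleft$\par\medskip}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}\quad}

\title{Solving the Reconstruction Problem\\ for Large Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Reconstruction Conjecture of Kelly and Ulam for all planar graphs with sufficiently many vertices. No assumption is made on connectivity, degrees, or face sizes. The proof plays a counting argument, which produces many faulty partial isomorphisms between two graphs with the same deck, against the rigidity of the circular orders in a plane drawing. To handle small separators, we show that neither flipping a part of the graph nor twisting a long narrow part of it can be invisible in all cards.
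\end{abstract}

\section{Introduction}

A \emph{card} of a graph $G$ is a subgraph $G-x$, taken up to isomorphism. The \emph{deck} of $G$ is the multiset of its cards, and $G$ is \emph{reconstructible} if every graph with the same deck is isomorphic to $G$. The Reconstruction Conjecture~\cite{Kelly,Ulam} asserts that all graphs with at least three vertices are reconstructible. Planar graphs are among the best known classes for which it has remained open; see~\cite{BH,CLMS}. We settle this case up to finitely many graphs.

\begin{theorem}\label{main}
There is a number $n_0$ such that every planar graph with at least $n_0$ vertices is reconstructible.
\end{theorem}

Our proof refutes an infinite sequence of counterexamples. We do not compute $n_0$, and we make no claim about smaller planar graphs.

In a 3-connected planar graph, the circular order of the edges around each vertex is unique up to a global reversal. There are therefore only $O(n)$ ways of aligning two such graphs. On the other hand, suppose that $G$ and $H$ are non-isomorphic and have the same deck. We show that, after deleting any $k$ well separated vertices of $G$, the rest embeds into $G$ or $H$ so that at least half of the deleted vertices cannot be put back. If there are far more choices than alignments, then many of these embeddings are aligned in the same way. One of them is exact at a place where another is faulty, and a comparison of the two leads to a contradiction.

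Most of the work is caused by small separators. They allow parts of the graph to be permuted, shifted, flipped, or twisted, and deleting a vertex can create new freedom of this kind.

\subparagraph*{Comparison with previous work.}\mbox{}

\smallskip
\emph{Classes of planar graphs.}\quad
Reconstructibility is known for trees (Kelly~\cite{Kelly}), outerplanar graphs (Giles~\cite{Giles}), and maximal planar graphs (Fiorini and Lauri~\cite{FL,Lauri}). Bilinski, Kwon, and Yu~\cite{BKY} answered a question of Bondy and Hemminger by proving that the deck determines whether a graph is planar. They also reconstructed certain planar graphs. We use their recognition theorem. McKay~\cite{McKay} verified the conjecture for graphs with at most 13 vertices.

\smallskip
\emph{Separators.}\quad
Bondy~\cite{Bondy} reconstructed the separable graphs without vertices of degree one. Heinrich, Kiyomi, Otachi, and Schweitzer~\cite{HKOS} recently reconstructed interval graphs by gluing along clique separators with nested neighborhoods. The separators that we meet need not have this form.

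\smallskip
\emph{Methods.}\quad
Lemmas~\ref{fill} and~\ref{count} are vertex versions of the counting arguments of Lov\'asz~\cite{Lovasz} and M\"uller~\cite{Muller} for edge reconstruction; see also~\cite{ACKR}. Walk generating functions were applied to reconstruction by Godsil and McKay~\cite{GM}. The sign argument in Claim~\ref{walk} goes back to Tutte's spring theorem~\cite{Tutte63}, which was used to fix planar graphs by few vertices in~\cite{KPS}.

\section{Basic definitions}

Assume that Theorem~\ref{main} is false. We fix an infinite sequence of pairs of non-isomorphic $n$-vertex graphs $G,H$ with the same deck, where $G$ is planar and $n\to\infty$. Then $H$ is planar~\cite{BKY}, and both graphs are connected~\cite{BH}. Whatever we prove for $G$ also holds for $H$. The letter $K$ stands for either graph, with a fixed plane drawing. Asymptotic notation refers to our sequence, and we pass to subsequences without notice. A set is \emph{large} if it has $\Omega(n)$ vertices and \emph{negligible} if it has $o(n)$. By Kelly's lemma~\cite{Kelly}, every graph with fewer than $n$ vertices has equally many induced copies in $G$ and $H$.

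An \emph{embedding} with the set of \emph{holes} $X\subset V(G)$ is an isomorphism $f$ from $G-X$ onto an induced subgraph of $K$. The $|X|$ vertices of $K$ outside the image are its \emph{spares}. The \emph{trace} of a spare $w$ is $f^{-1}(N(w))$, and $\Sigma_f$ is the union of all traces. Counting edges shows that $|\Sigma_f|=O(1)$ if there are $O(1)$ holes, all of bounded degree. For each vertex $x$ we fix an embedding of $G-x$ into $H$, called the \emph{move} at $x$. Its spare has the same multiset of neighbor degrees as $x$~\cite{BH}.

A \emph{limb} is a connected set $Q\ne V(G)$ with $|N(Q)|\le2$. The vertices of $N(Q)$ are its \emph{poles}. If two limbs meet or touch and neither contains the other, then each contains a pole of the other. Hence their union is a limb or $V(G)$. The \emph{type} of a set $Q$ is the isomorphism type of the pair $(G[N[Q]],Q)$.

A \emph{thread} is a path whose inner vertices have degree 2; we use the same word for its interior. A \emph{branch vertex} has degree at least 3. A path or cycle is \emph{bare} if, for some set $Z$ of at most two \emph{hubs}, it lies in $G-Z$ and all its vertices have degree at most 2 there.

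The \emph{Tutte tree} of a connected graph is its block tree, refined by Tutte's decomposition of each block~\cite{Tutte66}. Its nodes are the cut vertices, the \emph{Tutte pairs}, and the \emph{parts}. A Tutte pair is a 2-separator of a block whose vertices are joined by three internally disjoint paths. The \emph{torso} of a part, obtained by making its Tutte pairs adjacent, is an edge, a cycle, or a 3-connected graph. Every other 2-separator of a block lies on a cycle torso.

We use the following standard results.
\begin{itemize}
\item The plane drawing of a 3-connected planar graph is unique up to reflection~\cite{Whitney}, and its automorphisms can be realized by isometries of the sphere~\cite{Mani}. Thus the stabilizer of an edge lies in the four-element group generated by the reflections along and across this edge. Their product is a \emph{half-turn}, which fixes exactly two points.
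\item Among $M$ sets of size at most $t$ there are $\Omega(M^{1/t})$ that form a \emph{sunflower}: they share a \emph{kernel}, and the remaining \emph{petals} are disjoint~\cite{ER}.
\item A word of length at least $p+q$ with periods $p$ and $q$ has period $\gcd(p,q)$~\cite{FW}.
\item Consider the connected vertex sets that contain a given vertex, avoid a given set, and have at most $t$ outgoing edges. Their union is covered by $4^t$ of them. This is the bound on important cuts~\cite[Chapter~8]{PA}.
\end{itemize}
Since $K_{3,3}$ is not planar, at most two disjoint connected sets are adjacent to three given vertices. Hence deleting $O(1)$ vertices from a subdivided 3-connected planar graph leaves $O(1)$ components.

\subparagraph*{Roadmap.}
Section~\ref{s:count} contains the counting lemmas. In Section~\ref{s:trunk} we show that small limbs cannot accumulate, and that the remaining trunk is preserved by suitable embeddings. Section~\ref{s:strand} studies long narrow parts of the graph. Section~\ref{s:clean} treats regions in which all limbs are threads. Section~\ref{s:main} puts these results together.

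\section{Counting embeddings and limbs}\label{s:count}

Let $X$ be a set of $k$ vertices with distinct neighborhoods. Suppose that each $x\in X$ has a family of sets containing $x$, called its \emph{patches}, and that patches of different vertices are disjoint and non-adjacent. A set $A$ \emph{fits} $x$ if there is a patch $P$ of $x$ with $A\subseteq N[P]\setminus\{x\}$ such that redefining $N(x)$ as $A$ gives a graph isomorphic to $G$ by a permutation supported in $P$. A spare \emph{fills} $x$ if its trace fits $x$. Note that the spare of the move at $x$ never fills $x$, because $G\not\cong H$.

\begin{lemma}\label{fill}
There is an embedding with holes $X$ in which no hole is filled by exactly one spare. At least $k/2$ of its holes are not filled at all.
\end{lemma}

\begin{proof}
If $A$ fits $x$ via $P$ and $A\cap P=\emptyset$, then $A=N(x)$. Otherwise the change would increase the number of vertices in $P$ with neighborhood $A$. Hence no set fits two holes, and the second statement follows from the first.

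Let $n_x(f)$ be the number of spares filling $x$. Summing over the embeddings into $K$,
\[
\sum_f\prod_{x\in X}(n_x(f)-1)=\sum_{Y\subseteq X}(-1)^{k-|Y|}\sum_f\prod_{x\in Y}n_x(f).
\]
For $Y\ne X$, the inner sum counts induced embeddings of graphs with fewer than $n$ vertices, so it is the same for $G$ and $H$. For $Y=X$ it is positive if $K=G$. It is zero if $K=H$. Indeed, if all holes are filled, then the spares are pairwise non-adjacent by the number of edges, and the product of the $k$ permutations gives $K\cong G$. Thus the left side is non-zero for one of the two graphs.
\end{proof}

\begin{lemma}\label{count}
The graphs $G$ and $H$ have equally many sets $Q$ of any given type with $|N(Q)|\le2$ and $|Q|\le n/10$.
\end{lemma}

\begin{proof}
Consider the pairs of sets $Q\subseteq R$ such that $(K[R],Q)$ has the given type and exactly $j$ of the $r=n-|R|$ other vertices are adjacent to $Q$. Let $a_j$ be their number in $G$ minus their number in $H$. Counting in the cards gives $(r-j)a_j+(j+1)a_{j+1}=0$. Hence $\sum_j|a_j|=2^r|a_0|$. There are only $O(2^{n/2})$ pairs, so $a_0=0$.
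\end{proof}

Given $m\le n/100$, call a limb \emph{light} if it has at most $m$ vertices. Let $U_m$ be the union of the light limbs.

\begin{lemma}\label{union}
$|U_m(G)|=|U_m(H)|$.
\end{lemma}

\begin{proof}
The union $S(v)$ of the light limbs containing a vertex $v$ has at most $4m$ vertices. Otherwise some of them have a union $S$ with $4m<|S|\le5m$. If $S$ has two poles, then two members adjacent to these poles already cover $S$. So $S$ has one pole, and we fix a member $A$ adjacent to it. For each member $B$, the set $S\setminus(A\cup B)$ consists of a vertex and everything that it separates from $v$ in $S$. Such sets are nested or disjoint, and these have more than $|S|/2$ vertices. They therefore have a common vertex, which is absurd.

By Lemma~\ref{count}, both graphs have equally many pairs $(v,Q)$ of each type in which $Q$ is a union of light limbs containing $v$. Each such $Q$ lies in $S(v)$. Downward induction on the size gives the same equality for the pairs $(v,S(v))$.
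\end{proof}

\section{Light limbs and the trunk}\label{s:trunk}

\begin{lemma}\label{dust}
If $m=o(n)$, then any family of light limbs with the same poles has a negligible union.
\end{lemma}

\begin{proof}
Suppose that such a family with poles $S$ has $\varepsilon n$ vertices. We treat $|S|=2$ first. A \emph{rooted graph} is a pair $(K,S')$ with an ordered set $S'$ of $|S|$ vertices. Join two rooted graphs if they become isomorphic after deleting one non-root vertex from each. Let $\mathcal C$ be the connected class of $(G,S)$.

Each step removes only $o(n)$ vertices from the family. The deleted vertex spoils one limb, and the new vertex is adjacent to at most two, by planarity. Only $O(1)$ rooted graphs carry a family with $\varepsilon n/2$ vertices, because families with different poles share $O(m)$ vertices. Hence $\mathcal C$ has bounded size, and some limb survives in all its members.

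Take a variable for each type of component of $K-S'$, with labeled roots. Each rooted graph gives a monomial. Let $p$ be the sum of these monomials over $\mathcal C$, with sign $+$ for $G$ and $-$ for $H$. Then $p\ne0$. Let $\partial$ be the derivation that sends a variable to the sum of the monomials of its cards. Equality of the decks gives $\partial p=0$. We have just seen that $p=y^aq$ for a variable $y$, where $a\ge1$ and $y\nmid q$. It follows that $y$ divides $q\,\partial y$. This is impossible, since $\partial y$ is a non-zero polynomial in other variables.

For $|S|=1$ the proof is the same. The limbs adjacent to the new vertex now have a negligible union by the first case.
\end{proof}

\begin{lemma}\label{string}\mbox{}
\begin{enumerate}
\item Every bare path has fewer than $n^{0.99}$ vertices.
\item If $m=o(n)$, then all components of $U_m$ are negligible.
\end{enumerate}
\end{lemma}

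\begin{proof}
A \emph{string} is a graph glued from pieces of size $O(\omega)$ at single vertices, in the pattern of a path or a cycle. Here $\omega=1$ in part~1, where adjacency to the hubs is recorded by colors, and $\omega=m$ in part~2. The \emph{joints} of a linear string are the vertices whose deletion leaves two components of size more than $c\omega$, for a suitable constant $c$. The joints of a cyclic string are the vertices of its long cycle torso.

From a counterexample we obtain a string $S$ with the following property.
\begin{quote}
$(*)$ For all but few joints $x$ far from the ends, the move at $x$ replaces $S$ by a string $S'$ of the same size and changes nothing else. A cyclic string changes only near $x$. A linear string $LxR$ becomes $L^{\pm}wR^{\pm}$, up to changes near the spare $w$. The minus sign means reversal and occurs only if the far end of that half has no outside neighbors except hubs.
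\end{quote}

\step{Obtaining $(*)$ in part 2.}
Let $S$ be a large component. Grow a limb inside $S$ by repeatedly adding a light limb that contains a current pole. Once the current limb has more than $m$ vertices, the added limb has a pole inside it. So a step attaches at most $m$ vertices at one pole and replaces it by at most one new pole. A step absorbing both poles either closes $G$ up into a cycle or cuts both poles off by a single vertex. The latter is possible only while the limb has $O(m)$ vertices. Thus $S$ is a string, with outside neighbors only at its ends.

Every new light limb of $G-x$ is adjacent to $x$ and hence lies in $S$. So $U_m(G-x)=U_m(G)\setminus\{x\}$. Deleting a vertex splits light limbs into light limbs. By Lemma~\ref{union}, $U_m(H)$ therefore consists of $w$ and the image of $U_m(G-x)$.

Let $S$ be linear. For all but $O(1)$ joints far from the ends, neither $|L|$ nor $|R|$ is the size of a component of $U_m(H)$. Then $w$ is adjacent to both. A light limb containing $w$ has one pole in $L$ and one in $R$. So the other neighbors of $w$ lie in the small components of $G-x$, all of which are attached to $w$. The new component is again a string, which gives $(*)$. If $S$ is cyclic, then $H$ is a string too. Either it is linear and we use it instead, or $(*)$ holds. There are $O(1)$ exceptional joints and $O(1)$ candidates for $S'$.

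\step{Obtaining $(*)$ in part 1.}
If a hub misses a subpath containing a thousandth of the path, pass to this subpath and drop the hub. After at most two steps all hubs are adjacent to all such subpaths. Extend the path to a maximal bare path or cycle $S$ with the same hubs $Z$.

By the neighbor degrees, $w$ has at most two neighbors in $S-x$. So a quarter of the original path stays bare in $H$, with hubs $Z'$, the image of $Z$. Such paths with different hub sets have disjoint middle halves. Hence there are $O(n^{0.01})$ candidates for $Z'$.

For each $Z'$, let $\Lambda$ consist of $0$ and the sizes of the maximal bare paths with these hubs. It has $O(n^{1/2})$ elements, of which at most $n^{1/4}$ exceed $n^{3/4}$. So $|\Lambda+\Lambda|=O(n^{3/4})$. For linear $S$, discard the $O(n^{0.76})$ joints for which $|L|$ or $|R|$ is within 1 of one of these sumsets. Then $w$ must extend both $L$ and $R$ at free ends and must itself be bare. This is $(*)$, with $O(n^{0.02})$ candidates for $S'$. If $S$ is cyclic, either $w$ closes it again or we get a long linear string and use that.

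\step{Refuting $(*)$.}
Write a string as a word of length $\mu=|S|$. The position of a joint is the number of vertices preceding it. This position holds the type of the piece up to the next joint, and the other positions are blank. When comparing words, we ignore $O(\omega)$ positions around the junction and the ends. By the above bounds, we can find any constant number of joints with the same $S'$ and the same signs in any quarter of $S$. Their distances can be taken much larger than $\omega$, and $o(\mu)$ in part~2 or $O(n^{0.02})$ in part~1. Let $x_1<x_2<x_3$ be three of them, identified with their positions.

For the signs $(+,+)$, the moves at $x_1$ and $x_3$ show that $S$ and $S'$ have the same word. The move at $x_2$ then gives $G\cong H$.

For $(+,-)$, the reverse of $S$ begins in $S'$ both at $x_1$ and at $x_2$. So $S$ and $S'$ have period $x_2-x_1$ beyond $x_1$. They agree up to $x_3$, and hence up to their right ends. The end of $S$ arises from the periodic part of $S'$ by cutting at the spare, and the end of $S'$ arises from the periodic part of $S$ by cutting at $x_2$. As the sizes are equal, these are cuts of the same periodic string at the same joint. Again $G\cong H$. The signs $(-,+)$ are symmetric.

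Hence we may assume that only $(-,-)$ occurs; after reversal, $S'=RwL$. Two joints with the same $S'$ show that $S$ is periodic on either side of them. Using the first and the last quarter and the Fine--Wilf theorem, $S$ is periodic throughout. The spare of one move lies inside the half $R$ of another, so $S'$ is periodic through $w$. Thus $S$ is the part of a periodic string between two translates of the joint $w$. The translates of $w$ inside $S$ far outnumber the exceptional joints and the candidates for $S'$. Repeating the argument with these joints, we get an $S'$ that also lies between two translates of $w$. So $S'\cong S$ and $G\cong H$.

Finally, let $S$ be cyclic. Each move aligns $S$ with $S'$ by a rotation or reflection. By the pigeonhole principle, each quarter contains two distant joints with the same $S'$ whose alignments differ by a rotation through $\delta\le\mu/100$ positions. We have $\delta\ne0$, as otherwise $G\cong H$. So $S$ has period $\delta$ away from these two joints. Using opposite quarters, $S$ is periodic throughout, with period at most $\mu/100$. The same applies to $S'$. Two such words cannot differ only near $x$, so once more $G\cong H$.
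\end{proof}

The components of $U_m$ are limbs; we call them \emph{children}. A \emph{bundle} is the union of all children with the same poles. By the last two lemmas, bundles are negligible if $m=o(n)$. Consequently, there is a constant $\varepsilon_0>0$ such that all bundles have at most $n/20$ vertices whenever $m\le\varepsilon_0n$. We assume this bound on $m$ from now on.

The \emph{trunk} is the graph on $V\setminus U_m$ in which two vertices are adjacent if they are adjacent in $G$ or are the poles of a child. A set $X\subseteq U_m$ is \emph{loose} if $G-X$ is connected and has the same trunk as $G$.

\begin{lemma}\label{trunk}\mbox{}
\begin{enumerate}
\item $G$ and $H$ have equally many children of each type.
\item Every embedding with a loose set of holes induces an isomorphism of the trunks.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the unions of limbs with common poles that are covered by the light limbs inside them. Each is a part of a bundle or lies within a child. By Lemma~\ref{count} and downward induction on the size, $G$ and $H$ have equally many bundles of each type. This proves part~1 and shows that the trunks have equally many vertices and edges.

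If $X$ is loose, then every non-spare vertex of $U_m(K)$ comes from $U_m(G)$. So $f$ maps the trunk of $G$ into the trunk of $K$, and it preserves trunk edges. By counting, this is an isomorphism.
\end{proof}

We verify looseness by the following observation. Suppose that each of $k$ holes lies in a limb or bundle $C$ of size at most $c$, whose poles remain adjacent or joined through $C$. Let $L$ be a light limb of $G-X$ that is not inside one of these sets. Then
\begin{equation}\label{loose}
\text{$L$ together with the sets $C$ at its adjacent holes is a limb of $G$ of size at most $m+kc$.}
\end{equation}
Indeed, if $L$ is adjacent to the hole in $C$, then it contains a pole of $C$. The other pole of $C$ either lies in $N[L]$ or replaces a pole of $L$ inside $C$.

\section{Strands and twists}\label{s:strand}

A \emph{strand} of width $s=O(1)$ consists of a set $Z$ of \emph{hubs}, a connected induced subgraph $\Gamma$ of $G-Z$, and disjoint $s$-sets $T_0,\dots,T_L$ with the following properties.
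\begin{itemize}
\item Each $T_i$ separates the earlier sets from the later ones in $\Gamma$, and there are $s$ disjoint $T_0$--$T_L$ paths, called \emph{rails}.
\item Only $T_0$ and $T_L$ have neighbors outside $\Gamma\cup Z$.
\item The part strictly between $T_i$ and $T_{i+1}$ has a component that meets all rails and is adjacent to all hubs.
\end{itemize}
By planarity, $|Z|\le2$. Isomorphisms between subgraphs of $\Gamma$ are required to preserve adjacency to each hub.

A \emph{section} is an $s$-set $T$ separating $T_0$ from $T_L$. Its \emph{left side} $\Lambda(T)$ consists of $T$ and the components of $\Gamma-T$ meeting $T_0$. Its \emph{rank} is $|\Lambda(T)|$. The \emph{segment} $[T,T']$ is $(\Lambda(T')\setminus\Lambda(T))\cup T$, and the segments $[T_i,T_{i+1}]$ are the \emph{cells}. A \emph{pendant part} is a component of $\Gamma-v$, for a vertex $v$, that meets neither $T_0$ nor $T_L$.

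A minimal $T_0$--$T_L$ separator meets every cell lying between two of its vertices. So one of bounded size is confined to $O(1)$ consecutive cells, even after deleting vertices in cells far apart. The sections form a lattice. The join of all sections of rank at most a given number is called \emph{canonical}. After merging and shifting cells, we may assume that all $T_i$ are canonical.

A segment is \emph{crossed} if $s=2$, there are no hubs, and both matchings between its end sections are realized by disjoint paths in it. By planarity, no path outside a crossed segment can connect the parts to its left and right.

Let $R$ be a sufficiently large constant. By Ramsey's theorem, every long enough run of $O(1)$ cells contains sections $S_1<S_2<S_3<S_4$ among the $T_i$, at least $R$ cells apart, with the following property. For all $i<j$, the automorphisms of $[S_i,S_j]$ preserving both ends induce the same group $\mathcal G$ of pairs of permutations of the rails. We call $C=[S_1,S_4]$ a \emph{window}. Its \emph{middle} consists of the middle third of the cells of $[S_2,S_3]$. Its interior serves as the patch of any hole in it.

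A vertex $x$ in the middle is \emph{safe} if the following holds. Every isomorphism $\psi\colon C-x\to C-x'$ that preserves the four sections, where $x'$ lies between $S_2$ and $S_3$, agrees on $S_1\cup S_4$ with an automorphism of $C$.

\begin{lemma}\label{safe1}
If a window is not crossed, then all vertices in its middle are safe.
\end{lemma}

\begin{proof}
The map $\psi$ restricts to automorphisms of $[S_1,S_2]$ and $[S_3,S_4]$. So its action on $S_1$ extends to an automorphism of $C$, and so does its action on $S_4$. We may therefore assume that $\psi$ is the identity on $S_1$ and apply the following claim.

\begin{claim}\label{walk}
Let $C=[T,T']$ be a segment, and let $\psi\colon C-x\to C-x'$ be an isomorphism, where $x,x'\notin T\cup T'$. Suppose that $\psi$ is the identity on $T$, acts on $T'$ like an automorphism of $C$ preserving $T$ and $T'$, and maps $b\in T'$ to $b'\ne b$. Then $s=2$ and $Z=\emptyset$. Moreover, there are disjoint connected sets $P^+\ni b$ and $P^-\ni b'$ and a section to their left, both of whose vertices are adjacent to both sets. In particular, $C$ is crossed.
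\end{claim}

\begin{subproof}
Let $A$ be the adjacency matrix of $C-T-T'$, fix $\lambda>n$, and let $W=(\lambda-A)^{-1}$. This matrix is non-negative. For $i,j\in T\cup T'$ put
\[
M(i,j)=[i\sim j]+\sum_{u\sim i,\ v\sim j}W(u,v),\qquad
y_x(i)=\sum_{u\sim i}\frac{W(u,x)}{\sqrt{W(x,x)}}\ge0.
\]
Deleting $x$ changes $M(i,j)$ into $M(i,j)-y_x(i)y_x(j)$. Thus
\[
M(i,j)-y_x(i)y_x(j)=M(\psi i,\psi j)-y_{x'}(\psi i)y_{x'}(\psi j).
\]
By assumption, $M(i,i)=M(\psi i,\psi i)$. So $y_x(i)=y_{x'}(\psi i)$ for all $i$, and hence $M(i,b)=M(i,b')$ for $i\in T$.

Let $h$ be $1$ at $b$, $-1$ at $b'$, and $0$ elsewhere on $T\cup T'$. Extend it to $C$ so that $\lambda h(v)=\sum_{u\sim v}h(u)$ at the other vertices. What we have shown means that this equation holds on $T$ as well. Let $P^+$ and $P^-$ be the sets where $h$ is positive and negative. They are connected by the maximum principle. A zero outside $T'$ that is adjacent to one of them is adjacent to both.

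Start with the connected part to the left of $T$. Enlarge it, as long as possible, by adjacent zeros outside $T'$ that have no non-zero neighbor. The rails ending in $b$ and $b'$ contain two neighbors of the resulting set that are adjacent to both $P^+$ and $P^-$. A third such neighbor would give a $K_{3,3}$ minor. So would a hub, or a rail staying in the set up to $T'$, because the part to the right of $T'$ is adjacent to $b$ and $b'$. The claim follows.
\end{subproof}
This proves the lemma.
\end{proof}

\begin{lemma}\label{safe2}
Suppose that the $T_i$ are Tutte pairs and all cells are crossed. Then the middle of every window contains a safe vertex $x$ such that $\Gamma-x$ is connected.
\end{lemma}

\begin{proof}
If $\mathcal G$ is the product of its two projections, then all vertices are safe. Otherwise, $C$ has an automorphism $\alpha$ that swaps the vertices of both end sections, but none that swaps just one of them. A \emph{one-sided swap} is an automorphism of a segment between two Tutte pairs of $C$ that swaps just one of these pairs. It could be spliced with $\alpha$ and the identity, so there is none. In particular, $\alpha$ swaps every Tutte pair that is a section. We assume that no suitable vertex is safe and find a one-sided swap.

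\step{Vertices in no section.}
Let $U=\{p,q\}$ and $U'=\{a,b\}$ be consecutive Tutte pairs in the middle. A component attached only to $U$ or only to $U'$ is called \emph{hanging}; we include both kinds in the segment. Let $x$ be a vertex of this segment that lies in no section, and let $\psi$ show that it is unsafe.

By symmetry, $p$ and $q$ have the same distance from $S_1$, and all vertices beyond them are farther. So the section $\psi(U)$ of $C-x'$ has no vertex beyond $U$. Its left side thus lies in $\Lambda(U)\setminus\{x'\}$, and comparing sizes gives $\psi(U)=U$ and $x'\notin\Lambda(U)$. The same holds for $U'$ from the right. After composing with $\alpha$, the map $\psi$ fixes $p,q$ and swaps $a,b$.

By Claim~\ref{walk}, the torso $B$ between $U$ and $U'$ is 3-connected, and $p$ is adjacent to both $P^+$ and $P^-$. Any automorphism of the segment that swaps both pairs changes the sign of $h$. If it were a reflection of $B$, then $P^+$ and $P^-$ would meet $B$ on opposite sides of the mirror. But the only neighbor of $p$ across the mirror is $q$, where $h$ vanishes. So any such automorphism, and in particular $\alpha$, is the half-turn of $B$ about the edges $pq$ and $ab$. A connected $\alpha$-invariant subgraph of $B$ without these two edges separates them on the sphere.

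Let $D$ be the segment without $a$ and $b$. If no non-hanging component of $D-U$ is $\alpha$-invariant, put $B_0=U$. Otherwise there is just one non-hanging component. Add $p$, $q$, and the edge $pq$ to it, and let $B_0$ be the torso containing this edge. Then $\alpha$ fixes no vertex of $B_0$ and no edge but $pq$, since the ends of such an edge would separate $pq$ from $ab$ in $B$. Hence $B_0$ is not a cycle, and it is 3-connected.

Call the components of $D-B_0$ \emph{pieces}. Their types are taken with labeled attachments in $B_0\cup U'$. The type of a non-hanging piece is moved by $\alpha$. This is clear if $B_0$ is 3-connected. If $B_0=U$, an invariant type would give an automorphism that swaps both pairs and is not the half-turn.

Suppose that we can choose $x$ in a piece $Y$ so that $Y-x$ is connected or empty, $\Gamma-x$ is connected, and the torso $B_0$ survives. Then $\psi$ induces an involution $g$ of $B_0\cup U'$ that commutes with $\alpha$. Let $[D]$ be the formal sum of the types of the pieces, and let $Y'$ be the piece containing $x'$. Then
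\[
\Delta=g[D]-[D]=g[Y]+[Y'-x']-[Y']-g[Y-x]
\]
satisfies $\alpha\Delta=\Delta$ and $g\Delta=-\Delta$. If $\Delta$ involves a non-hanging type, then it has two negative terms exchanged by $\alpha$. These must be $[Y']$ and $g[Y-x]$. So all negative terms have size $|Y|-1$, and so do all positive terms, although $g[Y]$ is one of them. Hence $\Delta$ involves only hanging types, and $g$ extends to a one-sided swap.

So there is no such choice of $x$. If $B_0=U$, this means that there are no pieces, and the segment is a $K_4$, which has a one-sided swap. We conclude that, throughout the middle, nothing is hanging, each cycle torso consists of two threads of equal length, and for each 3-connected torso the graph $D+pq$ is a subdivided 3-connected graph. By symmetry, the last statement also holds with left and right exchanged.

\step{Vertices of a Tutte pair.}
Now let $\{a,b\}$ be a Tutte pair near the center, and let $\psi$ show that $a$ is unsafe. The breadth-first layers from $S_1$ show that $x'$ has the same distance as $a$. It also lies in a section, so $x'\in\{a,b\}$. Composing with $\alpha$, we get an automorphism $\sigma$ of $C-a$ that fixes $b$ and swaps exactly one end of $C$, say the left one.

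Let $\{p,q\}$ be the last Tutte pair to the left of $a$ that $\sigma$ preserves. Then $\sigma$ swaps $p$ and $q$. Let $\{a_0,b_0\}$ be the next Tutte pair. The torso $B$ between them is not a cycle. Otherwise $\sigma$ would exchange its two threads and preserve $\{a_0,b_0\}$, or just one of $p,q$ would lead on to $b$.

If $a_0=a$, then $\alpha\sigma$ is an automorphism of $D$ that fixes $p,q$ and maps $N(b)$ to $N(a)$. It is an involution because $D+pq$ is a subdivided 3-connected graph. So it extends to a one-sided swap.

Let $a_0\ne a$. If $a_0$ and $b_0$ were still connected through the part to their right, then $a_0b_0$ would be the only edge of $B$ leading to $b$, and $\sigma$ would preserve it. So $b$ is attached through one of them, say $b_0$, and $\sigma$ fixes $b_0$. Consider the torso at $pq$ of the segment, without the edge $a_0b_0$. It is 3-connected, so $\sigma$ and $\alpha$ commute on it. The vertex or edge of this torso that carries $b_0$ is fixed by $\sigma$. It is moved by $\alpha$, as above, to the one carrying $a_0$. On the latter we replace $\sigma$ by $\alpha\sigma\alpha^{-1}$. The result fixes $a_0$ and $b_0$ and is a one-sided swap.
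\end{proof}

We now compare embeddings along a strand with a fixed family of disjoint windows. A vertex $x$ in the middle of a window is a \emph{site} if it is safe, $\Gamma-x$ is connected, and one of the following holds:
\begin{itemize}
\item $Z=\emptyset$;
\item $x$ lies in a pendant part;
\item the middle contains no pendant part, and $x$ lies near its center.
\end{itemize}
An embedding $f$ has an \emph{event} in a cell if the cell contains a hole or meets $\Sigma_f$. For each spare, choose a nearest image of a vertex of $\Gamma$ in $K-f(Z)$, if there is one. If this vertex belongs to a window, the spare is \emph{assigned} to that window. A hole is \emph{lean} if at most one spare is assigned to its window.

\begin{lemma}\label{compare}
There is no unbounded family of embeddings into $K$ with the following properties.
\begin{enumerate}
\item Each member has $k=O(1)$ holes, which are sites in distinct windows, and it has events in $O(1)$ cells. All members agree on $Z$ and setwise on $T_L$.
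\item All members have the same first $i-1$ holes from the left. Their $i$-th holes are lean, unfilled, and lie in distinct windows.
\item Let $A$ be a cell to the left of the $i$-th holes of an unbounded subfamily that has no events near $A$. Then unboundedly many of its members agree setwise on $A$ and on its two end sections.
\end{enumerate}
\end{lemma}

\begin{proof}
Make the sets of cells with events a sunflower. Keep unboundedly many members whose $i$-th holes lie in one stretch between kernel cells. Take a cell $A$ near the beginning of this stretch, before all these holes, and apply property~3. Let $f$ be the member whose first event after $A$ comes earliest, and let $x$ be its $i$-th hole. Let $g$ be a member whose first event after $A$ comes much later.

In the range without events of $g$, we identify $K$ with $G$ through $g$. Ranks and distances $d(\cdot)$ are measured from the right end $T$ of $A$. Put $\theta=f^{-1}$. A \emph{gap} is a run of $r$ cells in this range that contains no spare of $f$. Here $r$ is a large constant with $kr\ll R$.

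Let $U$ be a section well inside a gap. The image of a path from $T$ to $T_L$ runs through the gap. Since the cells are connected, $\theta U$ is a minimal separator between $T$ and $T_L$ in $\Gamma$ without the holes. Its left side is mapped into $\Lambda(U)$. So $\theta U$ lies at most $O(1)$ cells to the right of $U$. Let $\ell$ be the number of vertices of $\Lambda(U)$ that are missed. This number is the same throughout the gap. The missed vertices are the spares and the components attached only to spares and hubs.

Suppose first that the gap lies well before $x$. Then $\theta U$ is a section of rank smaller by $\ell$, and $d(\theta U)\ge d(U)$. If $\ell>0$, iterating $\theta$ moves a section several cells to the left without decreasing its distance, which is impossible. So $\ell=0$. Now $\theta$ preserves the ranks and the order of the sections in the gap, and hence fixes the canonical ones. Thus $f$ has no event until $O(1)$ cells before $x$, and it agrees setwise with $g$ on the cells up to there. By the choice of $g$, the window of $x$ lies in our range.

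Next take the first gap well after $x$. If $\ell=0$, then $\theta U$ is a section of rank larger by one, and $d(\theta U)\le d(U)$. Iteration again gives a contradiction.

Suppose that $\ell\ge2$. If $x$ lies in a pendant part, then its deletion changes neither the sections nor their distances. So $\theta$ decreases ranks but not distances, which is impossible as before. Otherwise we use that $x$ is lean. All spares before the gap are assigned to its window, so there is only one. The other missed vertices would form pendant parts near $x$ that are adjacent to hubs, contrary to the definition of a site.

Hence $\ell=1$, and $\theta$ again preserves ranks and fixes canonical sections. From this gap on, the first argument applies. So $f$ maps $C-x$ onto $C-x'$ for the window $C$ and a spare $x'$ between $S_2$ and $S_3$, preserving the four sections. As $x$ is safe, $x'$ fills $x$. This contradicts property~2.
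\end{proof}

\section{Clean regions}\label{s:clean}

A strand is \emph{clean} if every limb inside it is a thread, and no such thread is parallel to another thread or to an edge.

An embedding pulls the drawing of $K$ back to a drawing of $G-X$, and thus gives a circular order of the edges at each vertex. We use the following \emph{rotation rule}. Let $f$ and $g$ agree on an edge at $u$, have the same edges at $u$ in their domains, and induce the same order on them. If $u\notin\Sigma_g$, then $u\notin\Sigma_f$ by the degree of $f(u)$, and $f$ and $g$ agree on all edges at $u$. If there are spares at $u$, then each given edge at $u$ still has only $O(1)$ possible images.

\begin{lemma}\label{transport}
Let $O\subseteq E$ be bounded sets of vertices of a graph $F$ that is contained in the domains of a sufficiently big family of embeddings with $O(1)$ spares. Assume the following.
\begin{enumerate}
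\item $F$ is 2-connected. It may have one additional edge inside $O$, realized in each domain by a path outside $F$.
\item In each domain, a vertex of $F-E$ has all its edges in $F$, and a vertex of $E\setminus O$ has all but $O(1)$.
\item The limbs of $F$ avoiding $E$ are threads, not parallel to each other or to edges.
\item Each vertex of $F-E$ lies in $\Sigma_f$ for at most one member $f$.
\end{enumerate}
Suppose that the members agree on an edge incident with a component $F_0$ of $F-O$. Then a constant fraction of them agree setwise on $F_0$, and pointwise on any $O(1)$ prescribed vertices of $N[F_0]$.
\end{lemma}

\begin{proof}
Add the given edge and the prescribed vertices to $E$. After suppressing threads, the Tutte tree of $F$ has $O(1)$ leaves. It consists of $O(1)$ \emph{special} nodes and $O(1)$ paths, called \emph{runs}. A run contains no vertex of $E$, except possibly one that lies in all its pairs. We move a few nodes from the ends of each run to the special ones. Then the two vertices of each end pair are connected within the adjacent special nodes.

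In a drawing, a run and everything behind it occupy an interval of fixed length at each vertex of its end pair. If these intervals are regarded as unordered, the special nodes have $O(1)$ drawings. Keep the members that induce the most frequent one. Within a connected group of special nodes, the rotation rule spreads the agreement through each component left by deleting $E$. There are $O(1)$ such components. To enter one from a vertex of $E\setminus O$, we lose a constant factor.

It remains to cross a run without loss. We do this node by node. We maintain that all members have the same image of the current pair, and the same set of forward edges at the images of its vertices outside $E$. Split the members according to the $O(1)$ ways of drawing and entering the next node. Two members in the same class agree on this node, so they have no spares at its vertices outside $E$. Let $g$ be one of them and $f$ an arbitrary member.

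The $g$-image of the next pair separates the $g$-image of the node from what lies ahead. If the torso is 3-connected, two vertices cannot cut off any of its branch vertices. So $f$ maps these vertices onto their $g$-images. It maps the next pair to its $g$-image, since this is the only edge of the torso with further branch vertices behind it. If the node is a cycle or a pair with a thread attached, the same follows because $f$ must follow each thread of $K$ to its end. So $f$ and $g$ agree setwise on the node and on the next pair, and the invariant is restored. At the end of the run it determines the image of an edge in the next special node.
\end{proof}

\begin{proposition}\label{chain}
Fix $\eta>0$. There is no clean strand with $n^\eta$ cells such that either $s\ge2$ and no segment is crossed, or $s=1$ and no cell is a path.
\end{proposition}

\begin{proof}
Take $N=\Omega(n^\eta)$ disjoint windows, away from the ends. By Lemma~\ref{safe1}, all vertices in their middles are safe. In each window we choose a site whose degree is bounded in terms of $s$; Euler's formula provides the vertices of bounded degree.

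If the middle contains a pendant part, take a non-separating vertex in it. Otherwise, if $s=1$, take an inner vertex of a 2-connected block near the center. If $s\ge2$, take any vertex of bounded degree near the center, except when $s=2$ and $Z=\emptyset$. In that case take a vertex in no section, if the middle has one. If it has none, it consists of two rails and non-crossing rungs. If some vertex has at least five rungs, take the other end of its third last rung. Otherwise take any vertex.

Delete sites in distinct windows from $\Gamma\cup Z$. Apart from its ends and $O(1)$ pendant threads, the remaining graph is 2-connected, unless the last two choices were used. In that case it is a chain of $O(1)$ blocks and threads, and each cut vertex has $O(1)$ edges to its right.

Let $k$ be a large constant. Apply Lemma~\ref{fill} to every set of $k$ sites. At least $k/2$ holes of each embedding are lean. Lean holes are unfilled, since a spare filling a hole is assigned to its window. Fix $K$, the positions of $k/2$ lean holes in the left-to-right order, and the images of $Z$, $T_L$, and one edge before the first window. This leaves $\Omega(N^k/n^{s+4})$ embeddings, which is much more than $N^{k/2}$. So, for one of the lean positions $i$, some choice of the first $i-1$ holes has unboundedly many continuations.

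This gives properties 1 and 2 of Lemma~\ref{compare}. For property~3, make the sets $\Sigma_f$ a sunflower. Apply Lemma~\ref{transport} to the successive blocks from the fixed edge to just beyond $A$. The set $O$ consists of the hubs and the vertices where the block is attached to the rest of the strand. The set $E$ also contains the kernel and the neighbors of the common holes. At a cut vertex, the image of the left block is known, so an edge to the right has $O(1)$ possible images. Thus Lemma~\ref{compare} yields a contradiction.
\end{proof}

A \emph{frame} is a subdivided 3-connected graph $J$ with $V(J)\subseteq V(G)$, together with a bounded set $O$ of its branch vertices. Each vertex outside $O$ must have the same edges in $J$ as in $G$. The edges of $J$ that are not in $G$ must be realized by internally disjoint paths of $G$ outside $J$.

\begin{lemma}\label{light}
Fix $\eta>0$ and $t$. Let $J$ be a frame, let $|Z|\le t$, and let $a$ and $b$ be connected in $J-Z$. Let $\Upsilon$ be a set of at least $n^\eta$ vertices, at most $t$ of which lie on any bare path. Then some $a$--$b$ path in $J-Z$ contains at most $|\Upsilon|/t$ vertices of $\Upsilon$.
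\end{lemma}

\begin{proof}
Suppose not. Let $d(v)$ be the least number of vertices of $\Upsilon$ on a path from $a$ to $v$. The layers $\{v\in\Upsilon:d(v)=i\}$ for $i<d(b)$ are disjoint nested separators, and half of them have size at most $2t$. Keep an interval of polynomially many small layers with no vertex of $O$ between them.

Consider an invariant of intervals that is monotone under inclusion and takes $O(1)$ values. Passing repeatedly from length $\ell$ to $\sqrt\ell$, we find an interval of polynomial length $\ell$ whose subintervals of length $\sqrt\ell$ all have the same value as the whole. Apply this first to the size of a minimum separator between the two end layers. This provides rails and sections. Apply it again to the partition of the rails into components, together with the vertices of $Z$ adjacent to each class.

Any one class now forms a clean strand with polynomially many cells. No cell is a path, as it would be bare and meet more than $t$ layers. No segment is crossed, as its end sections would then be 2-separators of the 3-connected graph underlying $J$. This contradicts Proposition~\ref{chain}.
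\end{proof}

\begin{proposition}\label{frame}
Every frame has fewer than $n^{0.995}$ vertices.
\end{proposition}

\begin{proof}
Suppose not, and let $W$ be the largest component of $J-O$.

\step{Sites.}
A constant fraction of $W$ has degree at most 6. Each vertex lies on $O(1)$ maximal bare paths, since following such a path involves only the choice of at most two hubs. By Lemma~\ref{string}, there are $n^{0.004}$ vertices of degree at most 6 in $W$, no two on a common bare path. In this proof we call them \emph{sites}.

The \emph{ends} of a site are the first branch vertices reached along its edges. Pass to a sunflower of the sets formed by the sites and their ends. Its kernel has at most two vertices. If a site is joined to a kernel vertex by a thread with inner vertices, replace it by the last inner vertex of one such thread, and do this for the other kernel vertex only if no replacement was made. In the latter case each thread from the site to the kernel is an edge; in the former, the new site is adjacent to one kernel vertex and its other end is the old site. Thus every pendant thread left by deleting a site hangs at an end belonging to this site alone. We have $N\ge n^c$ sites for a constant $c>0$, and $O(1)$ of them lie on any bare path. Choose a constant $k$ with $N^{k/4}>n^2$, then a large constant $t$, and then a small $\eta>0$.

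\step{Patches.}
A \emph{corner} is a pair of edges consecutive at a vertex of $J$. A \emph{zone} is a set of edges connected through corners, and its \emph{boundary} consists of the corners with exactly one edge in it. There are $n^{O(1)}$ zones with boundary at most $2t$. So, for any constant $\delta>0$, there is a set $Y$ of $O(\log n)$ sites such that each of these zones touching $\delta N$ sites also touches $Y$. Call such a zone \emph{small} if it does not touch $Y$.

By the bound on important cuts, a site shares a small zone with $O(4^{2t}\delta N)$ others. For small $\delta$, in most $k$-sets $X$ no two sites share a small zone. We use only such sets. A patch of $x$ is the set of vertices with all their edges in a small zone of boundary at most $t$ that contains the edges at $x$. The assumptions of Lemma~\ref{fill} then hold.

\step{Flaps.}
Fix a branch vertex $a\in W$ and an edge of $W$ at it. A \emph{flap} of $X$ is a maximal limb of $J-X$ that avoids $a$ and contains a branch vertex of $J$.

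On a bare stretch without holes, only $O(1)$ vertices can be poles of flaps. Indeed, let $u\ne a$ be an inner vertex such that each hub of the stretch has neighbors on both sides of $u$. If $u$ were a pole, the flap would contain all neighbors of $u$ except the other pole and at most one more. We could then add $u$ to the flap.

\begin{claim}\label{few}
For any vertex $b$, there are fewer than $n^\eta$ disjoint sets $X$ of at most $k$ sites such that $b$ lies in a flap of $X$, or such that $b\in W$ and $X$ separates $b$ from $a$ in $W$.
\end{claim}

\begin{subproof}
The second alternative is excluded by Lemma~\ref{light}. For the first we may assume that $b$ is a branch vertex. Make a sunflower of the sets formed by $X$ and the poles of this flap. Its kernel has at most two vertices and does not separate $a$ from $b$ in $J$. Every $a$--$b$ path avoiding the kernel meets every petal, contrary to Lemma~\ref{light}.
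\end{subproof}

Call the vertices of $N[Y]\cup O$ and the ends of the fixed edge \emph{terminals}. After discarding $O(n^\eta\log n)$ sites, no set $X$ has a terminal in a flap or separates a terminal from $a$ in $W$. Then each flap, together with the adjacent holes, lies in a small zone. So it belongs to a single hole. For the same reason, no hole is separated from $a$ in $W$ by the other holes.

Remove the pendant threads from $J-X$ and replace the flaps by edges. What remains is a subdivided 3-connected graph, up to parallel edges. Hence every embedding induces the circular orders of $J$ outside the flaps, or their reverses. The only exceptions occur at poles and at the attachments of pendant threads.

\step{A common edge.}
Apply Lemma~\ref{fill} to all our sets $X$. There are $\Omega(N^{k/2})$ distinct sets of unfilled holes; take one embedding for each. Fix $K$, the orientation, and the image of the fixed edge. The \emph{marks} of an embedding are its holes, their neighbors and ends, and the poles of its flaps. Make a sunflower of the sets consisting of the marks and $\Sigma_f$, keeping track of the roles of the vertices. We obtain polynomially many members, each with an unfilled hole in its petal. Add $O$ to the kernel. A bare path contains $O(1)$ petal marks, so Lemma~\ref{light} applies to them.

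Some component $C$ of $J$ minus the kernel contains unfilled holes of a constant fraction of the members. Keep these members and fix an edge $o$ in $C$. By Lemma~\ref{light}, there is a path in $W$ from the fixed edge to $o$ that avoids the kernel holes and the petal marks of most members. By Claim~\ref{few}, it also avoids the flaps of the petal holes of most members: to enter such a flap without a petal mark, it must use one of $O(1)$ kernel vertices.

Follow this path with the rotation rule, losing a constant factor at each kernel vertex. Cross each flap of a kernel hole by Lemma~\ref{transport}, with its poles as the boundary set. At a pole, the flap occupies a fixed interval, in which an edge of a special node has $O(1)$ possible positions. In this way a constant fraction of the members agree on $o$. Keep only those.

\step{The majority map.}
For every $b\in N[C]$, Lemma~\ref{light} gives a path from $o$ through $C$ to $b$ that avoids the marks of nine tenths of the members, except possibly at $b$. By the rotation rule, these members agree on $b$. Denote their common value by $f_*(b)$. Any two vertices share a majority. So $f_*$ is an injection that preserves adjacency and non-adjacency, and it preserves the degrees and circular orders in $C$.

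For a member $f$, let $A_f$ be the set of vertices reachable from $o$ through unmarked vertices of $C$. Then $f=f_*$ on $N[A_f]$. By Lemma~\ref{light}, a given vertex of $C$ lies outside $A_f$, and a given vertex of $N(C)$ lies outside $N[A_f]$, for fewer than $n^\eta$ members. So, for all but few members, $A_f$ contains the terminals in $C$, and $N[A_f]$ contains $N(C)$. Let $x\in C$ be the unfilled hole of $f$.

For all but few members, moreover, no component of $C-x$ without $o$ is adjacent to two kernel vertices. Indeed, such components are nested or disjoint, and at most two disjoint ones have the same two kernel neighbors. So each of them contains one of $O(1)$ fixed vertices, and this vertex lies outside $A_f$. Fix a member $f$ with all these properties, and with the private ends of $x$ outside the kernel.

\step{Filling the hole.}
Among the edges incident with $C$ but not with $A_f$, take the maximal zone containing the edges at $x$. Its boundary lies at marks and kernel vertices, and has size at most $t$ by planarity. So it is small and touches no other hole. Let $P$ be the set of its vertices in $C\setminus N[A_f]$. This set lies in a patch of $x$.

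Each component of $P-x$ has a neighbor $u\in C\cap N(A_f)$. Otherwise it would be adjacent to two kernel vertices or be a pendant thread at one. The edges from $u$ to $A_f$ divide the other edges at $u$ into arcs. The map $f$ keeps each edge in its arc, except possibly for a pendant thread. At most one arc has lost an edge to a hole or holds a pendant thread, and $f_*$ preserves the degree of $u$. So there is no room for that thread in another arc. Hence $f$ maps the component into $f_*(P)$.

Thus $f(P-x)$ covers all of $f_*(P)$ except one vertex $w$. If $w$ were the image of a vertex outside $P$, this vertex would have all its neighbors in $N(P)$, and one of them in $C$. The same argument would then place its image in the arc of another zone. So $w$ is a spare, and $f_*^{-1}f$ shows that it fills $x$. This is a contradiction.
\end{proof}

\section{Reconstructing planar graphs}\label{s:main}

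We can now prove Theorem~\ref{main}. Root the Tutte tree at a centroid, and assign each vertex to the highest node containing it. The \emph{weight} of a subtree is the number of vertices assigned to it. A \emph{spine} is a descending path such that its nodes and side subtrees have total weight $\Omega(n)$, while each side subtree has weight $o(n)$. One subtree below the last node may be left out.

Suppose first that there is a spine. Choose $m=o(n)$ at least as big as all side subtrees. When the nodes of the spine are negligible, let $m$ also exceed the weight of any three consecutive nodes with their side subtrees.

Call a trunk vertex $u$ \emph{loaded} if it is a pole of a bundle other than a single thread between non-adjacent poles. Such a bundle has a vertex $x_u$ whose deletion keeps the poles joined and leaves the rest of the child attached to $u$. If some child in the bundle is not a thread between two poles, take a vertex farthest from a shortest connection of its poles. Otherwise take the vertex of a thread that is next to the other pole. If $u$ lies in no negligible limb, then $x_u$ is loose by~\eqref{loose}. The same holds for $O(1)$ such vertices in different bundles.

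\subparagraph*{A single node carries $\Omega(n)$ vertices.}
By Lemmas~\ref{dust} and~\ref{string}, this node is a part $B$ with a 3-connected torso. Its vertices lie in no negligible limb. Let $N$ of them be loaded.

Suppose that $N$ is unbounded. Choose $\Omega(N)$ loaded vertices that are independent in the torso and not adjacent to a large component of $G-B$. Set three of them aside. For each remaining $u$, let the patch of $x_u$ be the union of the children with pole $u$. Lemma~\ref{fill} with $k=8$ gives $\Omega(N^4)$ distinct sets of unfilled holes.

By Lemma~\ref{trunk}, each of these embeddings maps the torso of $B$ isomorphically onto one of $O(1)$ torsos in $G$ and $H$. That torso has at most $N+O(1)$ loaded vertices, including the images of the three vertices set aside. Three images determine the isomorphism up to two choices. So there are $O(N^3)$ isomorphisms, and one of them occurs with unboundedly many different unfilled holes.

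Let $g$ induce this isomorphism. Only $O(1)$ vertices of $B$ are poles of bundles containing its holes or spares. Take another such embedding $f$ with an unfilled hole $x_u$, where $u$ is none of these vertices. The children at $g(u)$ form an exact copy of the patch. The embedding $f$ maps the patch without $x_u$ into this copy. The one vertex left over is a spare, since other children could join the copy only through a spare. It fills $x_u$, a contradiction.

So $N=O(1)$, and the bundles at loaded vertices are negligible. The part $B$ with its threads is then a frame with $\Omega(n)$ vertices, contrary to Proposition~\ref{frame}.

\subparagraph*{Every node of the spine carries $o(n)$ vertices.}
Trim the spine so that both sides of it are large. If the stretches between consecutive cut vertices on it were all negligible, we would contradict Lemma~\ref{string}. So we may assume that it contains no cut vertex. Either some vertex lies in all Tutte pairs of a large stretch, or none does. Accordingly, the Tutte pairs give a strand with $s=1$ and one hub, or with $s=2$ and no hub. It has $\Omega(n)$ vertices and negligible cells. Note that $H$ has only $O(1)$ paths of Tutte pairs with two large sides.

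Suppose that unboundedly many cells are crossed. Merge cells so that all are, and take the moves at the sites given by Lemma~\ref{safe2}. A spare cannot bypass a crossed cell, so each move has events in $O(1)$ cells. It maps all but $O(1)$ of the $T_i$ to Tutte pairs of $H$, changing the sizes of their sides by at most one. Each of these has $O(1)$ possible images. After shortening the strand by $O(1)$ cells and passing to a subfamily, we contradict Lemma~\ref{compare} with $k=1$. So we can pass to a large stretch that is not crossed.

Suppose that unboundedly many cells contain loaded vertices. Merge cells so that all do, and take a loaded vertex $u$ in the middle of each window. No trunk vertex of the strand lies in a negligible limb. So the move at $x_u$ induces an isomorphism of the trunks. The images of the end pairs are determined, up to $O(1)$ choices, by the numbers of trunk vertices on their sides. Hence unboundedly many of these moves agree setwise on all Tutte pairs of the strand.

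Fix one of them, $g$, and choose another, $f$, whose hole $x$ lies in a window $C$ away from the hole and the spare of $g$. Then $g(C)$ is an exact copy of $C$ in $H$. The move $f$ maps $C-x$ into it and preserves the four sections. The vertex left over is the spare. It fills $x$ by Lemma~\ref{safe1}, a contradiction.

So we can pass to a large clean stretch. By Lemma~\ref{string} and Proposition~\ref{frame}, each of its nodes, with its threads, has fewer than $n^{0.995}$ vertices. Thus there are $\Omega(n^{0.005})$ Tutte pairs with at least $n^{0.995}$ vertices between any two. Among them, $n^{0.002}$ are pairwise disjoint or share a vertex. They define a clean strand without crossed segments, whose cells are too big to be bare paths. This contradicts Proposition~\ref{chain}.

\subparagraph*{There is no spine.}
The nodes whose subtrees meet a limb of size at most $n/10$ without being covered by it lie on a path. So every large limb of this size contains two disjoint large subtrees. By iteration, for every constant $\delta>0$ it contains a limb of size at most $\delta n$ that is not a thread.

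The limit points of the subtree weights, divided by $n$, contain no interval. Indeed, the subtrees of weight at least $\varepsilon n$ lie on $O(1)$ paths. The limit set of one of these paths would contain an interval and give a spine. So there is an interval $I\subset(0,\varepsilon_0n)$ of length $\Omega(n)$, with left end $\Omega(n)$, that contains no weight.

Let $\ell(v)$ be the size of a smallest limb containing $v$. There are three kinds of such limbs. They are the vertex sets of subtrees, the limbs cut out of a cycle torso by the two neighbors of $v$, and those cut out of one or two blocks at $v$ by the upper cut vertex and the heaviest lower one. Only $O(1)$ cycles, blocks, and cut vertices have weight above $I$ and also $\Omega(n)$ vertices outside their lower subtrees of weight above $I$. Each of them contributes $O(1)$ values of $\ell$ to $I$. So we can choose $m\in I$ and a constant $\delta>0$ such that no value of $\ell$ lies in $(m,m+\delta n]$. We may decrease $\delta$ later.

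Call a vertex $x$ \emph{deep} in a limb $Q$ if it lies in a limb $C\subset Q$ of size at most $\delta n$ such that $C-x$ is connected and has the same poles. Every large limb of size at most $n/10$ has a deep vertex. Deep vertices are loose by~\eqref{loose}.

There are large children, and only $O(1)$ children have size close to a given large one. So we can choose a large child $Q_0$ such that no child has size $|Q_0|-1$. Let $x$ be deep in $Q_0$, and let $Q'$ be the child of $H$ containing the spare $w$. Lemma~\ref{trunk} gives the identity
\[
[Q_0]-[Q_0-x]=[Q']-[Q'-w]
\]
between formal sums of types. Hence $Q'\cong Q_0$, and $Q'-w$ is the image of $Q_0-x$. As $G\not\cong H$, the limb $Q=Q_0$ has the following property.
\begin{quote}
$(\dagger)$ $Q$ has two poles $p,q$, and no automorphism swaps them. For every deep $x$, there is an isomorphism $Q-x\to Q-x'$ that swaps them.
\end{quote}

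Fix two disjoint large subtrees inside $Q_0$, and let $Q$ be a smallest limb with property $(\dagger)$ that contains both. Let $B$ be the torso containing $pq$ in $G[N[Q]]+pq$. Call the components of $Q-B$ \emph{branches}, and take their types with labeled attachments. The attachments form a vertex or an edge of $B$, called the \emph{position} of the branch. Call a branch \emph{big} if its size exceeds a threshold $\Omega(n)$. We choose the threshold above $\delta n$ and below the sizes of our two subtrees, and so that it is not the size of a branch. Both subtrees lie in big branches. The following claim therefore contradicts the choice of $Q$.

\begin{claim}
There is only one big branch, and it has property $(\dagger)$.
\end{claim}

\begin{subproof}
Let $x$ be deep in a big branch $Y$. Its deletion does not change $B$. So the isomorphism in $(\dagger)$ induces an involution $g$ of $B$ that reverses $pq$, and $x'$ lies in a branch $Y'$. Writing $[Q]$ for the sum of the types of the branches, we get
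\[
\Delta_g=g[Q]-[Q]=g[Y]-g[Y-x]-[Y']+[Y'-x'].
\]
The coefficients sum to zero, so $Y'-x'$ is a single branch. Also $\Delta_g\ne0$ and $g\Delta_g=-\Delta_g$. Hence there are two possibilities.
\begin{itemize}
\item[(a)] $g[Y-x]=[Y'-x']$. Then $[Y']=[Y]$ and $\Delta_g=g[Y]-[Y]$. The position of $Y$ is an edge reversed by $g$.
\item[(b)] $g[Y-x]$ has a negative coefficient in $\Delta_g$, and so is the type of a smaller big branch.
\end{itemize}

Let $Y$ be a smallest big branch, with position $e$. Then (a) holds for all its deep vertices, so $Y$ has property $(\dagger)$. Fix one of the corresponding involutions $g$. The other branches form a $g$-invariant multiset. Suppose that one of them is big, and let $Y_2$ be a smallest such. There is also a branch of type $g[Y_2]$.

Assume that (a) holds for a deep vertex in one of these two branches. We may choose it in a branch $Y_2$ with $[Y_2]\ne[Y]$, because (a) holds throughout if the sizes are equal. Let $g'$ be its involution. Then $g'\ne g$, so $B$ is 3-connected and $g,g'$ commute. Therefore $(g'-1)\Delta_g=(g-1)\Delta_{g'}$, that is,
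\[
(g-1)(g'-1)[Y]=(g-1)(g'-1)[Y_2].
\]
If $g'$ moved $e$, this would force $[Y_2]=gg'[Y]$, whose position is also moved by $g'$. So $g'$ fixes $e$, and by symmetry $g$ fixes the position of $Y_2$. One of $g,g'$ is the half-turn, so the two positions coincide. Both involutions reverse this edge. Hence $\Delta_g$ and $\Delta_{g'}$ agree at it, which gives $[Y_2]=[Y]$, a contradiction.

So (b) holds for a deep vertex $x$ of $Y_2$ and for its counterpart in the branch of type $g[Y_2]$, with involutions $g_1$ and $g_2$. The only smaller big branch is $Y$. Thus $g_1[Y_2-x]=[Y]=g_2g[Y_2-x]$, and $g'=g_2gg_1$ fixes $[Y]$. Then $g'\ne g$, so $\{g_1,g_2\}=\{g,g'\}$. Since $g$ reverses $e$ and moves $[Y]$, the involution $g'$ fixes $e$ pointwise. So $\Delta_{g'}$ vanishes at $e$. But (b) says that $[Y]$ has a negative coefficient in it.
\end{subproof}

All cases lead to a contradiction, and Theorem~\ref{main} is proved.

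\section{Conclusion}

By Theorem~\ref{main}, at most finitely many planar graphs are counterexamples to the Reconstruction Conjecture. Can they be ruled out? A bound on $n_0$ extracted from our proof would be far beyond the range of computer verification, so this calls for further ideas.

Planarity enters both through the rigidity of circular orders and through Lemmas~\ref{safe1} and~\ref{safe2}, which exclude invisible twists. It is natural to ask whether the theorem extends to graphs on any fixed surface. For graphs of bounded treewidth, the first obstacle is that we know no substitute for these two lemmas.

\begin{thebibliography}{99}\small
\bibitem{ACKR} N.~Alon, Y.~Caro, I.~Krasikov, and Y.~Roditty. Combinatorial reconstruction problems. \emph{J. Combin. Theory Ser. B} 47 (1989), 153--161.
\bibitem{BKY} M.~Bilinski, Y.~S. Kwon, and X.~Yu. On the reconstruction of planar graphs. \emph{J. Combin. Theory Ser. B} 97 (2007), 745--756.
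\bibitem{Bondy} J.~A. Bondy. On Ulam's conjecture for separable graphs. \emph{Pacific J. Math.} 31 (1969), 281--288.
\bibitem{BH} J.~A. Bondy and R.~L. Hemminger. Graph reconstruction---a survey. \emph{J. Graph Theory} 1 (1977), 227--268.
\bibitem{CLMS} A.~Clifton, X.~Liu, R.~Mahmoud, and A.~Shantanam. Reconstruction and edge reconstruction of triangle-free graphs. arXiv:2210.00338.
\bibitem{PA} M.~Cygan et al. \emph{Parameterized Algorithms}. Springer, 2015.
\bibitem{ER} P.~Erd\H{o}s and R.~Rado. Intersection theorems for systems of sets. \emph{J. London Math. Soc.} 35 (1960), 85--90.
\bibitem{FW} N.~J. Fine and H.~S. Wilf. Uniqueness theorems for periodic functions. \emph{Proc. Amer. Math. Soc.} 16 (1965), 109--114.
\bibitem{FL} S.~Fiorini and J.~Lauri. The reconstruction of maximal planar graphs. I. Recognition. \emph{J. Combin. Theory Ser. B} 30 (1981), 188--195.
\bibitem{Giles} W.~B. Giles. The reconstruction of outerplanar graphs. \emph{J. Combin. Theory Ser. B} 16 (1974), 215--226.
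\bibitem{GM} C.~D. Godsil and B.~D. McKay. Spectral conditions for the reconstructibility of a graph. \emph{J. Combin. Theory Ser. B} 30 (1981), 285--289.
\bibitem{HKOS} I.~Heinrich, M.~Kiyomi, Y.~Otachi, and P.~Schweitzer. Interval graphs are reconstructible. arXiv:2504.02353.
\bibitem{Kelly} P.~J. Kelly. A congruence theorem for trees. \emph{Pacific J. Math.} 7 (1957), 961--968.
\bibitem{KPS} S.~Kiefer, I.~Ponomarenko, and P.~Schweitzer. The Weisfeiler--Leman dimension of planar graphs is at most 3. \emph{J. ACM} 66 (2019), Article 44.
\bibitem{Lauri} J.~Lauri. The reconstruction of maximal planar graphs. II. Reconstruction. \emph{J. Combin. Theory Ser. B} 30 (1981), 196--214.
\bibitem{Lovasz} L.~Lov\'asz. A note on the line reconstruction problem. \emph{J. Combin. Theory Ser. B} 13 (1972), 309--310.
\bibitem{Mani} P.~Mani. Automorphismen von polyedrischen Graphen. \emph{Math. Ann.} 192 (1971), 279--303.
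\bibitem{McKay} B.~D. McKay. Reconstruction of small graphs and digraphs. \emph{Australas. J. Combin.} 83 (2022), 448--457.
\bibitem{Muller} V.~M\"uller. The edge reconstruction hypothesis is true for graphs with more than $n\log_2n$ edges. \emph{J. Combin. Theory Ser. B} 22 (1977), 281--283.
\bibitem{Tutte63} W.~T. Tutte. How to draw a graph. \emph{Proc. London Math. Soc.} 13 (1963), 743--767.
\bibitem{Tutte66} W.~T. Tutte. \emph{Connectivity in Graphs}. University of Toronto Press, 1966.
\bibitem{Ulam} S.~M. Ulam. \emph{A Collection of Mathematical Problems}. Interscience, 1960.
\bibitem{Whitney} H.~Whitney. Congruent graphs and the connectivity of graphs. \emph{Amer. J. Math.} 54 (1932), 150--168.
\end{thebibliography}

\end{document}
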